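# Nonergodic directions have dimension one half: a dichotomy for all orbit closures of translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the almost-everywhere Hausdorff dimension of the set of nonergodic directions in every $GL_2^+(\mathbb R)$-orbit closure of translation surfaces. It is $1/2$, unless the orbit closure has rank one and no disconnected boundary surface. In that case every direction on every surface is ergodic or completely periodic. In particular the Masur–Smillie constant is $1/2$ in every stratum of abelian differentials of genus at least two. Non-unique ergodicity has Hausdorff codimension $1/2$ in every Rauzy class of genus at least two, and in Thurston's sphere of projective measured foliations.

## 1. Introduction

For a translation surface $X$, let $NE(X)\subset\mathbb{RP}^1$ be the set of directions in which the straight-line flow is not ergodic for area. Let $NUE(X)\supset NE(X)$ be the set of directions in which it is not uniquely ergodic. Throughout, $\dim$ of a set means Hausdorff dimension.

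**Previous results.** Kerckhoff, Masur and Smillie [KMS] showed that $NUE(X)$ has measure zero. Masur [M2] proved that
$$\dim NUE(X)\le \tfrac12 \tag{1}$$
for every $X$, and for every quadratic differential. Masur and Smillie [MS] showed that on each component of each stratum, with a few low-complexity exceptions, the dimension is almost everywhere a positive constant. The constant is known to be $1/2$ in the following cases:

- $\mathcal H(2)$, by Athreya and Chaika [AC];
- the hyperelliptic components, by Chaika and Masur [CM], who asked about all other Rauzy classes;
- one further component of $\mathcal H(g-1,g-1)$ for each $g\ge3$, by Wei [We].

For smaller orbit closures, Cheung [Ch] and Cheung, Hubert and Masur [CHM] treated slit double covers of tori. Wei and Yang [WY] obtained dimension $1/2$ for every non-Veech surface in the genus two eigenform loci of nonsquare discriminant.

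**New results.** An *orbit closure* means a $GL_2^+(\mathbb R)$-orbit closure in a stratum. Its measure, rank and boundary are recalled in §2.

**Theorem A.** *Let $\mathcal M$ be an orbit closure in genus at least two.*

*(a) Suppose that $\mathcal M$ has rank at least two, or that its boundary contains a disconnected surface. Then for almost every $X\in\mathcal M$ and every open arc $I$ of directions,*
$$\dim\,(NE(X)\cap I)=\dim\,(NUE(X)\cap I)=\tfrac12 .$$

*(b) Otherwise, on every $X\in\mathcal M$, every direction is ergodic or completely periodic. In particular $NE(X)$ is countable.*

Only countably many directions are not minimal, so (a) is a statement about minimal nonergodic flows.

**Corollary B.** *The nonergodic directions have dimension $1/2$ almost everywhere in every component of every stratum of abelian differentials of genus at least two. The same holds in every stratum of nonsquare quadratic differentials with at most simple poles, other than $\mathcal Q(-1^4)$, $\mathcal Q(2,-1^2)$ and $\mathcal Q(2,2)$.*

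**Corollary C.** *Let $\pi$ be any irreducible permutation of $d$ letters whose suspensions have genus at least two. In the $(d-1)$-simplex of lengths, the non-uniquely ergodic interval exchanges have dimension $d-\frac32$. So do those that are minimal and not ergodic for Lebesgue measure.*

**Corollary D.** *If $3g-3+n\ge2$, the non-uniquely ergodic foliations have Hausdorff codimension exactly $1/2$ in $\mathcal{PMF}(S_{g,n})$.*

The theorem does not decide whether an individual, atypical surface can have dimension strictly between $0$ and $1/2$.

**Method.** As in [MS], a nonergodic direction arises from a sequence of subsurfaces whose successive symmetric differences have summable areas. Earlier proofs build a large tree of such sequences, and must show that enough descendants are again suitable for branching. We replace the tree by a Markov chain that moves within an $SL_2(\mathbb R)$-orbit and exactly preserves the measure restricted to a set of good surfaces. Stationarity keeps the descendants good. As a result, *one* sequence of subsurfaces per surface suffices, under a very weak growth bound (§3). Sections 4 and 5 produce that sequence.

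## 2. Background

Let $G=SL_2(\mathbb R)$ and $a_t=\mathrm{diag}(e^t,e^{-t})$, and let $u_s$ be the horizontal shear. We write $|A|$ for area and $v\times w=\det(v,w)$. Let $\Sigma$ be the singular set of $X$, and $\Lambda(X)\subset\mathbb R^2$ the set of holonomy vectors of saddle connections. Periods are written $x+iy$, with $x,y\in H^1(X,\Sigma;\mathbb R)$. We use the following results.

**(F1) Structure** [EMi, EMM, F]. The orbit closures are exactly the irreducible $GL_2^+(\mathbb R)$-invariant closed algebraic subvarieties of strata. In period coordinates, $\mathcal M$ is locally a finite union of branches $V_{\mathbb C}=V+iV$, where $V\subset H^1(X,\Sigma;\mathbb R)$ is a subspace. The area-one locus carries an ergodic $G$-invariant probability measure $\mu$ in the Lebesgue class. The *rank* is half the dimension of the image of $V$ in absolute cohomology.

Since $\mathcal M$ is closed, a path in the stratum that starts in $\mathcal M$ and whose periods move linearly in $V_{\mathbb C}$ stays in $\mathcal M$.

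Two saddle connections or cylinders are *$\mathcal M$-parallel* if they define proportional functionals on $V$. Call $X$ *generic* if it lies on only one branch and all its parallel saddle connections are $\mathcal M$-parallel. Generic surfaces form an invariant set of full measure.

**(F2) Counting** [M1, V, EMa]. Let $N(X,R)=\#\{v\in\Lambda(X):|v|\le R\}$. Then $N(X,R)\le C(X)R^2$ for every $X$, and $\int N(X,R)\,d\mu=O(R^2)$.

**(F3) Cylinders.** For a core curve $\alpha$, let $\alpha^*\in H^1(X,\Sigma;\mathbb R)$ be intersection with $\alpha$.

- If a maximal family of $\mathcal M$-parallel cylinders has heights $h_i$ and coherently oriented cores $\alpha_i$, then its *twist class* $\sum h_i\alpha_i^*$ lies in $V$ [Wr, Theorem 5.1].
- The rank is at least two if and only if some surface in $\mathcal M$ has parallel cylinders that are not $\mathcal M$-parallel [Wr, Theorem 1.10].
- In rank one, every cylinder direction is completely periodic [Wr, Theorem 1.5]. Moreover, ratios of circumferences of parallel cylinders are uniformly bounded [MW, Theorem 5.1].
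- Every orbit closure contains a horizontally periodic surface [SW].

**(F4) Mixing** [AG; AGY for strata]. There is $\kappa>0$ such that, with $\Theta$ denoting differentiation along $SO(2)$,
$$\Big|\int f\cdot (f\circ a_t)\,d\mu-\Big(\int f\,d\mu\Big)^2\Big|\le Ce^{-\kappa|t|}\big(\|f\|_2+\|\Theta f\|_2\big)^2 .$$

**(F5) Boundary** [MW; CW, Theorem 1.2 and §2]. A sequence $X_k$ *converges* to a possibly disconnected translation surface $X_\infty$ with marked points if two conditions hold:

- the complements of shrinking neighbourhoods of the marked points embed in $X_k$, with the pulled-back forms converging;
- the injectivity radius tends to zero uniformly outside the images.

Every sequence of area-one surfaces has a convergent subsequence, possibly with loss of some or all of the area. The limits of sequences in $\mathcal M$ that leave the stratum form its *boundary*.

The boundary meets each stratum in an invariant algebraic variety that is locally a finite union of linear subspaces. Suppose $X_k\to X_\infty$. For large $k$, the space $H=H^1(X_\infty,\Sigma_\infty;\mathbb R)$ embeds naturally in $H^1(X_k,\Sigma;\mathbb R)$. Along a subsequence, $(V\cap H)_{\mathbb C}$ is a branch of the boundary at $X_\infty$, where $V_{\mathbb C}$ is a branch of $\mathcal M$ at $X_k$.

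Marked points occur in an auxiliary orbit closure in §4. The results above hold in that setting too, as one sees by passing to branched covers.

## 3. A criterion for dimension one half

A *piece* of $X$ is a pair $(v,A)$. Here $v\in\Lambda(X)$, and $A$ is a union of components of the complement of $\Sigma$ and the saddle connections parallel to $v$. Thus $A$ is invariant under the flow in direction $v$. For a given $v$, the number of choices of $A$ is bounded in terms of the genus.

Call $X$ *approximable* if there are a constant $C$ and pieces $(v_n,A_n)$ such that, for all large $n$,
$$|v_n|\le e^{n^C},\qquad |v_n\times v_{n+1}|\ge e^{-n^C},\tag{2}$$
$$|A_n\triangle A_{n+1}|\le Cn^{-2},\qquad \min(|A_n|,|X\setminus A_n|)\ge 1/C.\tag{3}$$
Pieces may repeat, and their directions need not converge. Approximability is $GL_2^+(\mathbb R)$-invariant.

**Theorem 3.1.** *If the approximable surfaces have positive measure in $\mathcal M$, then the conclusion of Theorem A(a) holds.*

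The chain is built from the following form of Gibbs resampling.

**Lemma 3.2.** *Let $\phi_s$ be a measure-preserving flow on a finite measure space $(W,\rho)$. Let $F\subset W$ have positive measure, and let $L>0$. Given $z\in F$, choose $b\in[0,L]$ uniformly, put*
$$S=\{s\in[-b,L-b]:\phi_sz\in F\},$$
*and choose $s\in S$ uniformly. If $z$ has law $\rho|_F/\rho(F)$, then so does $\phi_sz$. Moreover, for every $\eta\ge0$,*
$$\mathbb P(|S|\le\eta L)\le\eta\,\rho(W)/\rho(F).$$

*Proof.* Put $z_0=\phi_{-b}z$. The pair $(z_0,b)$ has density $1_F(\phi_bz_0)/(L\rho(F))$ on $W\times[0,L]$. Given $z_0$, the variables $b$ and $b+s$ are therefore independent and uniform on the set $\{t\in[0,L]:\phi_tz_0\in F\}$, which has length $|S|$. So $\phi_{b+s}z_0$ and $\phi_bz_0$ have the same law. The law of $z_0$ has density $|S|/(L\rho(F))$, which gives the inequality. ∎

### Proof of Theorem 3.1

**Step 1: the chain.** We work with area-one surfaces. We equip them with a basis of $H_1(X;\mathbb Z/3)$, so that they have no automorphisms. This replaces $\mu$ by a $G$-invariant probability measure on a finite cover.

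By measurable selection, there are a set $E$ of positive measure and measurably chosen pieces $(v_n(X),A_n(X))$ for $X\in E$ that satisfy (2) and (3), with one constant $C\ge1$ and one threshold for $n$. Put
$$K_n=\exp(n^C),\qquad L_n=\exp(n^{C+2}).$$
Shrinking $E$ and enlarging $C$, we may also assume that
$$|v_n(X)|\ge K_n^{-1},\qquad N(X,R)\le CR^2\qquad(X\in E).\tag{4}$$

Let $\hat\mu$ be the measure on triples $(X,v,A)$ given by $\mu$ and counting measure on pieces. It is $G$-invariant, and (F2) gives $\hat\mu\{|v|\le R\}=O(R^2)$.

The stabilizer of $v$ in $G$ consists of the maps $u^v_s(z)=z+s(v\times z)v$. Define a flow by
$$\phi_s(X,v,A)=u^v_s\cdot(X,v,A).$$
The map $(X,v,A)\mapsto v$ is equivariant onto the homogeneous space $\mathbb R^2\setminus\{0\}$. Hence $\hat\mu$ disintegrates into measures on the fibres that are invariant under the stabilizers. So $\phi_s$ preserves $\hat\mu$.

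Fix a large integer $m$, and choose $X_m$ with law $\mu|_E/\mu(E)$. Given $X_n$, apply Lemma 3.2 to the point $(X_n,v_n(X_n),A_n(X_n))$, with
$$W=\{|v|\le K_n\},\qquad F=\{(X,v_n(X),A_n(X)):X\in E\},\qquad L=L_n .$$
Note that $\hat\mu(F)=\mu(E)$. We obtain a set $S_n$, a time $s_n$, and a surface $X_{n+1}\in E$ with the same law as $X_n$. Writing $v_n=v_n(X_n)$, we have
$$X_{n+1}=u^{v_n}_{s_n}X_n,\qquad v_n(X_{n+1})=v_n,\qquad A_n(X_{n+1})=u^{v_n}_{s_n}A_n(X_n).\tag{5}$$
In particular $v_n$ and $v_{n+1}$ are consecutive chosen vectors of $X_{n+1}$, so they satisfy (2).

Call step $n$ *good* if $|S_n|\ge L_nK_n^{-3}$ and $|s_n|\ge L_nK_n^{-4}$. By Lemma 3.2 the first condition fails with probability $O(K_n^{-1})$. When it holds, the second fails with probability at most $2K_n^{-1}$. Also, for every interval $J$ determined by the past,
$$\mathbb P(s_n\in J\text{ and step }n\text{ is good}\mid\text{past})\le |J|K_n^3/L_n.\tag{6}$$

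For large $m$, all steps are good with positive probability. Call such a trajectory *good*. For a positive measure set of starting surfaces $X=X_m$, good trajectories have positive conditional probability. Fix such an $X$. The implied constants below do not depend on $n$ or on the trajectory.

**Step 2: a good trajectory gives a nonergodic direction.** Put $g_m=\mathrm{Id}$ and $g_{n+1}=g_nu^{v_n}_{-s_n}$, so that $X=g_nX_n$. Let
$$w_n=g_nv_n=g_{n+1}v_n\in\Lambda(X).$$
For every vector $z$,
$$g_{n+1}z=g_nz-s_n(v_n\times z)w_n.$$

We claim that $\|g_n\|\le K_n^3|w_n|$. This holds for $n=m$. If it holds for $n$, then, since $|s_n|\ge L_nK_n^{-4}$ and $m$ is large,
$$\|g_{n+1}\|\le 2K_n|s_n||w_n|,$$
$$|w_{n+1}|\ge\Big(\frac{|s_n|}{K_n}-K_n^3K_{n+1}\Big)|w_n|\ge\frac{|s_n||w_n|}{2K_n}.$$
Hence $\|g_{n+1}\|\le4K_n^2|w_{n+1}|$, which proves the claim.

These inequalities also give $|w_{n+1}|/|w_n|=L_n\exp O(n^C)$. With $R_n=L_m\cdots L_{n-1}$, it follows that
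$$|w_n|=R_n\exp O(n^{C+1}).\tag{7}$$
We have $|w_n\times w_{n+1}|=|v_n\times v_{n+1}|\le K_nK_{n+1}$. Summing the angles between consecutive lines $\mathbb Rw_n$ shows that they converge to a direction $\theta$, with
$$\angle(w_n,\theta)\le (R_nR_{n+1})^{-1}\exp O(n^{C+1}).\tag{8}$$

Let $B_n=g_nA_n(X_n)\subset X$. By (5), we also have $B_n=g_{n+1}A_n(X_{n+1})$. Applying (3) on $X_{n+1}$ gives $|B_n\triangle B_{n+1}|\le Cn^{-2}$. Thus $1_{B_n}\to1_B$ in $L^1$ for some set $B$ with $0<|B|<1$.

The set $B_n$ is invariant in direction $w_n$. With consistent orientations, the time-$t$ maps in these directions preserve area and converge almost everywhere to the time-$t$ map in direction $\theta$. They therefore converge strongly as operators on $L^1$. So $B$ is invariant in direction $\theta$, and $\theta\in NE(X)$.

**Step 3: dimension.** Let $\nu$ be the law of $\theta$, restricted to good trajectories. It is a nonzero measure carried by $NE(X)$. Let $I$ be an arc with $|I|\le R_n^{-2}$. We bound the probability of each sequence $(w_m,\dots,w_n)$, and then count the sequences that can lead to $I$.

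Suppose the past up to $X_i$ is known and $w_{i+1}$ is prescribed. Then $z=g_i^{-1}w_{i+1}$ is determined, and
$$v_{i+1}=z+s_i(v_i\times z)v_i,\qquad |v_i\times z|=|v_i\times v_{i+1}|\ge K_i^{-1}.$$
Since $|v_{i+1}|\le K_{i+1}$, this confines $s_i$ to an interval of length $2K_i^2K_{i+1}$. By (6), the good trajectories with any prescribed $(w_m,\dots,w_n)$ have total probability at most $R_n^{-1}\exp O(n^{C+1})$.

Now fix one good trajectory with limit in $I$, with data $w_i,g_i,X_i$. Let $(w_i')$ come from any other such trajectory. For $m<i\le n$ and $j\in\{i-1,i\}$, (8) gives
$$\angle(w_i',w_j)\le(R_iR_j)^{-1}\exp O(i^{C+1}).$$
Together with (7), this yields
$$|g_i^{-1}w_i'\times v_j|=|w_i'\times w_j|\le\exp O(i^{C+1}).$$
By (2), applied to the basis $v_{i-1},v_i$, we get $|g_i^{-1}w_i'|\le\exp O(i^{C+1})$.

But $g_i^{-1}w_i'\in\Lambda(X_i)$ and $X_i\in E$. By (4), there are at most $\exp O(i^{C+1})$ possibilities for $w_i'$. So at most $\exp O(n^{C+2})$ sequences lead to $I$, and
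$$\nu(I)\le R_n^{-1}\exp O(n^{C+2}).$$
If $R_{n+1}^{-2}<|I|\le R_n^{-2}$, then $\log(1/|I|)\asymp n^{C+3}$, so $\nu(I)\le|I|^{1/2-o(1)}$. The mass distribution principle gives $\dim NE(X)\ge1/2$.

**Step 4: almost every surface and every arc.** The function $\dim NE(X)$ is $G$-invariant. By ergodicity it is at least $1/2$ almost everywhere.

For $\beta<1/2$ put $p(I)=\mu\{X:\dim(NE(X)\cap I)>\beta\}$. The group $G$ acts transitively on open arcs with distinct endpoints, so $p$ is constant on them. Letting the arcs increase to the complement of a point shows that $p=1$. Taking countably many $I$ and $\beta$, and using (1), finishes the proof. ∎

**Remark 3.3.** Call a subset of $X$ *symmetric* if it is preserved by the finite group of affine automorphisms with derivative $\pm\mathrm{Id}$. If all the $A_n$ are symmetric, then so is $B$. The conclusion then holds for the directions that admit a nontrivial symmetric invariant set.

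## 4. Rank at least two

**Proposition 4.1.** *If $\mathcal M$ has rank at least two, then a positive measure set of its surfaces is approximable, by symmetric pieces.*

We find a proper horizontally invariant subsurface $\Omega$ and nearly fill it with parallel cylinders. The cylinders are first found on a closed surface that has the same horizontal dynamics as $\Omega$.

### 4.1. The subsurface

By (F3), some surface has two parallel cylinders, with cores $\alpha$ and $\Gamma$, that are not $\mathcal M$-parallel. Let $\tau\in V$ be the twist class of the cylinders $\mathcal M$-parallel to $\alpha$. Then $\tau(\Gamma)=0$.

Move to a nearby generic surface, and apply a matrix making $\alpha$ horizontal and $\Gamma$ vertical. Call the result $X_*$, with periods $x+iy$. Let $D$ be the union of its open vertical cylinders. By (F3), $\sigma=[1_D\,dx]\in V$. Put
$$V_0=\{\xi\in V:\xi(\alpha)=0\}.$$
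Then $y\in V_0$. By genericity, every class in $V_0$ vanishes on every horizontal saddle connection.

Every vertical core is $\mathcal M$-parallel to $\Gamma$, so $\tau$ vanishes on it. All its crossings with the horizontal cores that define $\tau$ have the same sign, so it misses $\alpha$. Hence $\sigma\in V_0$, and therefore no horizontal saddle connection meets $D$.

Let $\Omega$ be the component containing $\Gamma$ of the complement of $\Sigma$ and the horizontal saddle connections. It contains a vertical closed geodesic, so it is not a horizontal cylinder. It is therefore a minimal component, and it is disjoint from the cylinder of $\alpha$.

A *leg* is an incoming or outgoing horizontal separatrix in $\Omega$, followed until it first meets $\Gamma$. The legs and $\Gamma$ cut $\Omega$ into finitely many rectangles. Each horizontal side of a rectangle consists of a leg, a possibly empty chain of saddle connections, and another leg. Distinct legs have distinct endpoints on $\Gamma$.

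Shrink all horizontal lengths outside $D$ to zero. The rectangles and legs remain nondegenerate, and the horizontal saddle connections disappear. Gluing the rectangles along the legs and $\Gamma$ gives a closed connected translation surface $X'$. Its marked set $\Sigma'$ consists of the singular ends of the legs, and $X'\setminus\Sigma'$ is homeomorphic to $\Omega$.

Classes in $V_0$ vanish on the collapsed edges. So restriction defines a linear map
$$r:V_0\to H^1(X',\Sigma';\mathbb R).$$
Let $V'=r(V_0)$. The periods of $X'$ are $r\sigma+i\,ry$.

For small $q=(\xi,\eta)\in V_0\times V_0$, define nearby surfaces by their periods:
$$X(q):\ (x+\xi)+i(y+\eta),\qquad X'(q):\ r(\sigma+\xi)+i\,r(y+\eta).$$
The horizontal saddle connections persist on $X(q)$ and bound a region $\Omega(q)$. On both surfaces the closed geodesic $\Gamma$ and the legs persist, and the rectangles become parallelograms.

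Parametrize $\Gamma$ by height. The displacement between two leg endpoints is the value of $y+\eta$ on a path of the form leg, arc, leg. It is therefore the same on both surfaces. This gives:

> **(★)** The horizontal return maps to $\Gamma$ on $X'(q)$ and $X(q)$ coincide. Corresponding parallelograms have equal heights and uniformly comparable widths. The resulting piecewise affine map $\psi_q:X'(q)\to\Omega(q)$ distorts area by a bounded factor.

### 4.2. The auxiliary orbit closure

**Lemma 4.2.** *For small $q$, the surfaces $X'(q)$ form an open subset of a branch of an orbit closure $\mathcal N$.*

If $\mathcal M$ is a component of a stratum, this is immediate: $r$ is onto, and $\mathcal N$ is a component of a stratum.

*Proof.* For small $\eta\in V_0$, the cylinders of $D$ remain vertical on $X(0,\eta)$, with unchanged widths. Multiply horizontal lengths outside $D$ by $\varepsilon\in(0,1]$. The resulting surfaces have periods
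$$\varepsilon x+(1-\varepsilon)\sigma+i(y+\eta)\in V_{\mathbb C},$$
so they lie in $\mathcal M$. Outside a discrete set of $\varepsilon$, they lie on only one branch.

Decompose each minimal component of $X_*$ that meets $D$ into rectangles as above. As $\varepsilon\to0$ these rectangles converge, and the rest of the surface has area tending to zero. So the surfaces converge to the disjoint union $X_\infty(\eta)$ of the collapsed components, one of which is $X'(0,\eta)$.

The space $H$ of (F5) consists of the classes supported in these components. It does not depend on $\eta$, and $V\cap H\subset V_0$.

By (F5), $(V\cap H)_{\mathbb C}$ is a branch of the boundary at $X_\infty(\eta)$. In particular it contains the periods of $X_\infty(\eta)$. Thus $r(y+\eta)\in r(V\cap H)$ for all small $\eta\in V_0$, and so $r(V\cap H)=V'$.

Order the components of $X_\infty(0)$, and take the irreducible component of the boundary that contains this branch. Project it to the stratum of $X'$. The closure $\mathcal N$ of the image is an irreducible invariant algebraic variety. Its dimension is the generic rank of the projection, which is $\dim V'$. It contains a neighbourhood of $X'$ in $V'_{\mathbb C}$. Now apply (F1). ∎

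**Lemma 4.3.** *There is a horizontally periodic $Z\in\mathcal N$, with cores $\gamma_i$ and heights $h_i$, such that every combination of the $\gamma_i^*$ tangent to $\mathcal N$ is a multiple of $\sum h_i\gamma_i^*$.*

*Proof.* Choose a horizontally periodic $Z\in\mathcal N$ with the fewest horizontal cylinders. Shear it so that it has no vertical saddle connection.

Suppose another combination were tangent. Then we could vary the heights linearly within $\mathcal N$, keeping horizontal coordinates fixed, until some but not all of them vanish.

The surface does not degenerate in this process. Indeed, the vertical flow is minimal, so the core of a surviving cylinder and the vertical separatrices up to it cut $Z$ into rectangles. Every edge of this decomposition keeps positive length. The final surface therefore lies in $\mathcal N$ and has fewer cylinders, a contradiction. ∎

Normalize $Z$ to have area one, and fix a period chart at $Z$. Let $U_\delta$ be the ball of radius $\delta^2$, in the area-one locus of $\mathcal N$, about the rotation of $Z$ by angle $\delta$.

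**Lemma 4.4.** *There is $C_1$ with the following property. For almost every area-one $Y\in\mathcal N$ and all large $n$, there is $t\in[0,n^{C_1}]$ with $a_{-t}Y\in U_{n^{-2}}$.*

*Proof.* Choose smooth functions $f_n\ge0$ of integral one, supported in $U_{n^{-2}}$, with $\|f_n\|_2+\|\Theta f_n\|_2=O(n^b)$ for some fixed $b$. By (F4), the average $T^{-1}\int_0^Tf_n\circ a_{-t}\,dt$ has variance $O(n^{2b}/T)$. For $T=n^{2b+2}$ it therefore vanishes on a set of measure $O(n^{-2})$. Apply the Borel–Cantelli lemma. ∎

### 4.3. Proof of Proposition 4.1

The map $q\mapsto X'(q)$ is an affine submersion to $\mathcal N$. So for almost every small $q$, both $X(q)$ and $X'(q)$ are generic, and Lemma 4.4 applies to $X'(q)$. Here we rescale $Z$ and $U_\delta$ to the area of $X'(q)$.

Fix such a $q$. Constants may now depend on it. Let $n$ be large, put $\delta=n^{-2}$, and let $t$ be given by Lemma 4.4.

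**A short path to a periodic surface.** In the chart at $Z$, let $x_1+iy_1$ be the periods of $a_{-t}X'(q)$. Let $y_0$ be the imaginary part of the periods of $Z$. For $s\in[0,1]$, let $Z_s\in\mathcal N$ have periods
$$x_1+i\big((1-s)y_0+sy_1\big).$$
Then $Z_0$ is horizontally periodic, with the same cores and heights as $Z$.

Measure lengths of paths with the norm
$$\|\zeta\|=\sup_\beta|\zeta(\beta)|/|\mathrm{hol}(\beta)|$$
of [AGY], where $\beta$ ranges over saddle connections. This norm is locally comparable to the Euclidean norm, so the path $Z_s$ has length $O(\delta)$.

Applying $a_t$ multiplies a purely imaginary tangent vector by $e^{-t}$. It multiplies each $|\mathrm{hol}(\beta)|$ by at least $e^{-t}$. Hence the path $a_tZ_s$, which ends at $X'(q)$, also has length $O(\delta)$. Using a linear right inverse of $r$, we can write
$$a_tZ_s=X'(q_s),\qquad q_1=q,\qquad |q_s-q|=O(\delta).$$

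**Transferring the cylinders.** The horizontal cylinders of $Z$ persist on $Z_s$, where they cover all but $O(\delta)$ of the area. They give cylinders $E_i$ on $X'(q_s)$ of height $\asymp e^{-t}$. Their cores have holonomy $(e^t\ell_i,e^{-t}\epsilon_i)$, with $\ell_i\asymp1$ and $\epsilon_i=O(\delta)$. For $s=0$ we have $\epsilon_i=0$. For $s=1$ we have $|\epsilon_i|\asymp\delta$, by the choice of $U_\delta$.

The cylinder $E_i$ contains horizontal segments of length at least a constant times $1/\delta$, while return times to $\Gamma$ are bounded. So $\Gamma$ crosses $E_i$ in a segment $J_i$ of length $\asymp e^{-t}$.

Flowing horizontally once around $E_i$ translates $J_i$ by $-e^{-t}\epsilon_i=O(\delta|J_i|)$. Away from ends of length $O(\delta|J_i|)$, this map is a single iterate of the return map to $\Gamma$, and it meets no discontinuity.

By (★), the same iterate sweeps out an immersed parallelogram in $\Omega(q_s)$ that contains no singularity. Its left and right sides are subsegments of $J_i$, which overlap except for a proportion $O(\delta)$. Join the two copies of each point of the overlap by a straight segment in the parallelogram. This gives a family of parallel closed geodesics, homotopic in $\Omega$ to $\gamma_i$.

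These geodesics lie in a cylinder $\tilde E_i\subset\Omega(q_s)$, which contains $\psi_{q_s}(E_i)$ up to area $O(\delta)$. Therefore
$$\Big|\Omega(q_s)\setminus\bigcup_i\tilde E_i\Big|=O(\delta).\tag{9}$$
The core of $\tilde E_i$ has vertical holonomy $e^{-t}\epsilon_i$ and horizontal holonomy $\asymp e^t$.

**The cylinders are parallel.** At $s=0$ the $\tilde E_i$ are horizontal, fill $\Omega(q_0)$, and have heights $e^{-t}h_i$. Consider the twist class of all cylinders of $X(q_0)$ that are $\mathcal M$-parallel to $\tilde E_1$. It lies in $V$ by (F3), and it vanishes on $\alpha$. Its image under $r$ is
$$e^{-t}\sum_{i\in S}h_i\gamma_i^*\in V',\qquad S=\{i:\tilde E_i\text{ is }\mathcal M\text{-parallel to }\tilde E_1\}.$$
By Lemma 4.3, $S$ contains every index. So the $\gamma_i$ define proportional functionals on $V$. Hence the $\tilde E_i$ are also parallel at $s=1$, that is, on $X(q)$.

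**Conclusion.** On $X(q)$, let $v$ be the holonomy of a horizontal saddle connection. Let $b_n$ be the holonomy of a boundary saddle connection of $\tilde E_1$, and put $B_n=\bigcup_i\tilde E_i$. Then $(v,\Omega(q))$ and $(b_n,B_n)$ are pieces.

The vector $b_n$ has length $O(e^t)$, and its length is at least that of the shortest saddle connection of $X(q)$. Its slope has absolute value $\asymp\delta e^{-2t}$. Thus $|v\times b_n|\ge c\,\delta e^{-2t}$ for some $c>0$.

Use $(v,\Omega(q))$ for even $n$ and $(b_n,B_n)$ for odd $n$. Since $t\le n^{C_1}$, condition (2) holds. Condition (3) follows from (9), because $\Omega(q)$ misses the cylinder of $\alpha$.

To obtain symmetric pieces, replace each set by the union of its images under the automorphisms with derivative $\pm\mathrm{Id}$. This multiplies the error in (9) by at most a constant. Since $X(q)$ is generic, $\sigma$ vanishes on its horizontal saddle connections, so none of them crosses $\Gamma$. Hence $\Omega(q)$ is a minimal component. Its images are minimal components too, so they still miss the cylinder of $\alpha$.

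Thus $X(q)$ is approximable by symmetric pieces for almost every small $q$. The surfaces $X(q)$ fill an open subset of the hypersurface on which $\mathrm{hol}(\alpha)$ is constant. Rotating and scaling them gives a set of positive measure in $\mathcal M$. ∎

## 5. Rank one

**Proposition 5.1.** *If $\mathcal M$ has rank one and a disconnected boundary surface, then a positive measure set of its surfaces is approximable.*

*Proof.* **A family tiled by rectangles.** Let $X_k\to X_\infty$, with $X_\infty$ disconnected and each $X_k$ generic. Choose two nonparallel cylinders on $X_\infty$. Applying a convergent sequence of matrices, we may assume that their cores $\alpha_1,\beta_1$ have holonomy $(1,0)$ and $(0,1)$ on $X_\infty$ and on every $X_k$. By (F3), the $X_k$ are horizontally and vertically periodic, with bounded circumferences. Hence so is $X_\infty$.

Fix a large $k$ for which (F5) applies. Let $\alpha_i$ and $\beta_j$ be the horizontal and vertical cores of $X_k$. Choose signs so that its periods are $\sum w_j\beta_j^*+i\sum h_i\alpha_i^*$, with all $w_j,h_i>0$. Put
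$$P=\Big\{x=\sum w_j\beta_j^*\in V:\ w_j>0,\ x(\alpha_1)=1\Big\},$$
$$Q=\Big\{y=\sum h_i\alpha_i^*\in V:\ h_i>0,\ y(\beta_1)=1\Big\}.$$
The horizontal and vertical cylinders intersect in rectangles. Resizing these rectangles gives surfaces $X(x,y)\in\mathcal M$ for $(x,y)\in P\times Q$.

By genericity, all horizontal and vertical saddle connections have constant length in this family. So the convex sets $P$ and $Q$ are bounded. The area can be written as a function of $x$ alone and as a function of $y$ alone, so it is constant. We work on that area level.

By (F5), the periods $x_\infty+iy_\infty$ of $X_\infty$ lie in $V_{\mathbb C}$. Thus $(x_\infty,y_\infty)\in\overline P\times\overline Q$. Its nonzero coefficients correspond exactly to the cylinders that come from $X_\infty$.

Fix one component of $X_\infty$. Let $A$ and $B$ be the unions of the horizontal and of the vertical cylinders of $X(x,y)$ that come from it. Cores coming from different components are disjoint. Summing the areas of rectangles therefore gives
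$$|A\triangle B|=O(|x-x_\infty|+|y-y_\infty|).\tag{10}$$
Near $(x_\infty,y_\infty)$, both $A$ and its complement have area bounded below.

**The twist torus.** Let $T=\{\xi\in V:\xi(\alpha_1)=0\}$, and let $p$ be its dimension. Elements of $T$ vanish on all horizontal saddle connections, so they are combinations of the $\alpha_i^*$. Hence $Q$ is open in $\{y\in T:y(\beta_1)=1\}$. The analogous statement holds for $P$.

It follows that $(g,x,y)\mapsto gX(x,y)$, with $g\in G$, gives local coordinates on our area level. In these coordinates $\mu$ is a multiple of Haar measure times Lebesgue measure.

Let $T_{\mathbb Z}\subset T$ consist of the classes that twist each horizontal cylinder an integral number of full turns. Consider the image of $T$ in the torus of all horizontal twists of $X_k$. Its closure is a subtorus whose twists stay in $\mathcal M$, so it is tangent to $T$. Thus the image is closed, and $T_{\mathbb Z}$ is a lattice in $T$.

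With $\chi$ ranging over the nonzero vectors of the dual lattice, put
$$\kappa(y)=\inf_\chi|\chi|^p|\chi(y)|.$$
Summing the measures of slabs shows that $\{y\in Q:\kappa(y)<\varepsilon\}$ has measure $O(\varepsilon)$. Define $\kappa(x)$ in the same way, using vertical twists.

The surfaces $gX(x,y)$ with $\|g\|\le2^l$ and $\min(\kappa(x),\kappa(y))<8^{-l}$ have measure $O(2^{-l})$. By the Borel–Cantelli lemma, for almost every $X$ there is $c(X)>0$ such that
$$\kappa(x),\kappa(y)\ge c(X)\|g\|^{-3}\quad\text{whenever }X=gX(x,y).\tag{11}$$

**One improving move.** The orbit $sy$ in $T/T_{\mathbb Z}$ enters every ball of radius $\delta$ by time $O(\delta^{-2p}/\kappa(y))$. To see this, take a bump function $f$ of mean one in the ball. Its average along the orbit over $[0,S]$ differs from $1$ by at most
$$\sum_{\chi\ne0}\frac{|\hat f(\chi)|\,|\chi|^p}{S\kappa(y)}=O\Big(\frac{\delta^{-2p}}{S\kappa(y)}\Big).$$

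By convexity, $P$ contains a ball of radius $\asymp\delta$ whose centre $x^*$ is within $O(\delta)$ of $x_\infty$. Given $(x,y)$, we have $x^*-x\in T$. Choose $s$ so that $sy\equiv\tau\pmod{T_{\mathbb Z}}$, where $\tau$ is within a sufficiently small multiple of $\delta$ of $x^*-x$. Then $x'=x+\tau-\tau(\beta_1)y$ lies in that ball, and
$$u_{s-\tau(\beta_1)}X(x,y)\cong X(x',y).$$
This isomorphism preserves each horizontal cylinder.

So a shear of size $O(1+\delta^{-2p}/\kappa(y))$ brings $x$ within $O(\delta)$ of $x_\infty$, while keeping $y$ and $A$. In the same way, a vertical shear improves $y$ while keeping $x$ and $B$.

**Iteration.** Start with any $X=g_0X(x_0,y_0)$ satisfying (11). Such surfaces have positive measure. Alternate the two moves, with $\delta=4^{-j}$ at step $j$. We obtain representations $X=g_jX(x_j,y_j)$ with
$$|x_j-x_\infty|+|y_j-y_\infty|=O(4^{-j}),\qquad \log\|g_{j+1}\|\le4\log\|g_j\|+O(j+1).$$
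Hence $\log\|g_j\|=O(4^j)$.

Fix one horizontal and one vertical saddle connection of the family. Together with $A$ and $B$, they give two pieces of $X$ for each representation. Consecutive representations share a piece, so we may label the two pieces of the $j$-th representation $\Pi_j$ and $\Pi_{j+1}$.

Their vectors have length $\exp O(4^j)$, and their cross product has a fixed nonzero absolute value. By (10), their sets differ by area $O(4^{-j})$.

For $j=1,2,\dots$ in turn, go back and forth between $\Pi_j$ and $\Pi_{j+1}$ for $2^j+1$ moves, ending at $\Pi_{j+1}$. In the resulting sequence, stage $j$ occupies indices $n\asymp2^j$. So (2) and (3) hold. ∎

**Proposition 5.2.** *Suppose $\mathcal M$ has rank one and no disconnected boundary surface. Then every direction on every $X\in\mathcal M$ is ergodic or completely periodic.*

*Proof.* Let $X$ have area one, and suppose its vertical direction is not completely periodic.

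Suppose an area-one surface in $\mathcal M$ has a cylinder of circumference less than $\varepsilon$. By (F3), it is covered by boundedly many parallel cylinders of circumference $O(\varepsilon)$. One of them has height at least a constant times $1/\varepsilon$. For a small fixed $\varepsilon$, this cannot happen in two directions at once, since a short closed geodesic would have to cross that tall cylinder.

If $a_tX$ had such a short cylinder for all large $t$, then by continuity these cylinders would all come from one direction on $X$. That direction would have to be vertical, contrary to our assumption. So there are times $t_k\to\infty$ at which $a_{t_k}X$ has no cylinder of circumference less than $\varepsilon$.

Pass to a subsequence converging to some $X_\infty$. A point of small injectivity radius is either close to a singularity or on a short closed geodesic. So no area is lost in the limit. By hypothesis, $X_\infty$ is connected.

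We finish with the argument behind Masur's criterion [M2]; see also [Mc]. Let $A\subset X$ be vertically invariant. A closed rectangle in $X_\infty\setminus\Sigma_\infty$ gives rectangles $R_k\subset X$ of fixed area and of width tending to zero.

Given $\eta>0$, choose a continuous $f$ with $\|f-1_A\|_1<\eta$. By uniform continuity, the averages of $f$ over the vertical segments of $R_k$ differ from one another by $o(1)$. The corresponding averages of $1_A$ equal $1_A$. So $1_A$ is within $\eta+o(1)$ of a constant in $L^1(R_k)$.

Since $\eta$ is arbitrary, the density of $A$ in $R_k$ tends to $0$ or $1$ along a subsequence. Choose one subsequence that works for a countable cover of $X_\infty\setminus\Sigma_\infty$ by interiors of rectangles. Overlapping rectangles give the same limit. As $X_\infty$ is connected and has area one, $|A|\in\{0,1\}$. ∎

**Proof of Theorem A.** Part (a) follows from Theorem 3.1 together with Propositions 4.1 and 5.1. Part (b) is Proposition 5.2. ∎

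## 6. Proofs of the corollaries

Marking regular points does not affect ergodicity. Forgetting them is a linear submersion in period coordinates. So almost-everywhere statements pass to strata with marked points.

**Corollary B.** A component of a stratum of abelian differentials of genus $g$ is an orbit closure of rank $g$, so Theorem A(a) applies.

Now take a component of a stratum of nonsquare quadratic differentials of genus $g$, with $2k$ singularities of odd order. Its orientation double covers form an orbit closure of rank $g+k-1$. The only nonempty strata with $g+k-1<2$ are the three listed.

In all other cases, Proposition 4.1 and Remark 3.3 apply. Almost surely, every arc contains a set of directions of dimension $1/2$ that admit a nontrivial invariant set preserved by the deck involution. Such sets descend to the quadratic differential. The upper bound is (1). ∎

The last two corollaries follow by slicing, as in [AC].

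**Lemma 6.1.** *Let $U,U'\subset\mathbb R^d$ be nonempty open sets, and let $F\subset U$ be Borel. Suppose that $\dim(F\cap(\lambda+\mathbb R\tau))=1/2$ for almost every $(\lambda,\tau)\in U\times U'$. Then $\dim F=d-1/2$.*

*Proof.* For almost every $\tau\in U'$, a positive measure family of lines parallel to $\tau$ meets $F$ in dimension $1/2$. This gives $\dim F\ge d-1/2$ by [Mat, Theorem 7.7].

If the inequality were strict, $F$ would contain a compact set of positive finite $s$-dimensional measure for some $s>d-1/2$. By [Mat, Theorem 10.10], for almost every $\tau$, a positive measure family of lines parallel to $\tau$ would meet it in dimension $s-d+1>1/2$. This contradicts the hypothesis. ∎

**Corollary C.** Let $U=\mathbb R_+^d$, and let $U'$ be the open cone of suspension data for $\pi$. The pairs $(\lambda,\tau)\in U\times U'$ are local period coordinates for the suspensions $X(\lambda,\tau)$, and
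$$u_sX(\lambda,\tau)=X(\lambda+s\tau,\tau).$$
So the exchange with lengths $\lambda+s\tau$ is a return map for the flow in direction $(-s,1)$ on $X(\lambda,\tau)$.

By Theorem A(a), Lemma 6.1 applies to both sets of length vectors in the statement. These sets are cones of dimension $d-1/2$. Hence they meet the simplex in dimension $d-3/2$. ∎

**Corollary D.** The principal stratum on $S_{g,n}$ has simple zeros, and simple poles at the punctures. Its double covers have rank $3g-3+n\ge2$.

Outside countably many hyperplanes in train-track charts, every measured foliation is the vertical foliation of a differential in this stratum. Cover the stratum by countably many period charts $U\times U'$ with $U$ convex, where the real parts $U$ are linear coordinates on $\mathcal{MF}$. Lines $\lambda+s\tau$ again correspond to arcs of directions.

By the proof of Corollary B and by (1), Lemma 6.1 applies in each chart. So non-unique ergodicity has codimension $1/2$ in $\mathcal{MF}$. The set is invariant under scaling, so the same holds in $\mathcal{PMF}$. ∎
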